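\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lhd$}}{\end{proof}}
\setlist[enumerate]{label={\normalfont(\roman*)},itemsep=1pt,topsep=3pt}

\newcommand{\MSO}{\ensuremath{\mathrm{MSO}}\xspace}
\newcommand{\CMSO}{\ensuremath{\mathrm{CMSO}}\xspace}
\newcommand{\SET}{\mathsf{SET}}
\newcommand{\ORD}{\mathsf{ORD}}
\newcommand{\rep}{\mathsf{rep}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\bw}{bw}
\DeclareMathOperator{\lw}{lw}

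\title{Transducing trees from set systems of bounded width\\ without counting quantifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Campbell and K\"ohler showed that the tree of a laminar set system can be obtained by a transduction in monadic second-order logic (\MSO). We extend this to every class of set systems that can be described by trees at all. For each $k$, an \MSO-transduction turns any set system of hyper-rankwidth at most $k$ into a labelled tree on which a fixed \CMSO-formula defines the set system. The same holds for structures with arbitrary relations and set predicates. This proves Boja\'nczyk's conjecture that all classes of bounded width have definable tree decompositions, whose case of graphs was recently settled by Siebertz. It also proves a conjecture of Boja\'nczyk and Ohlmann on rank-decreasing transductions. On the way, we show that \MSO transduces a decomposition of \emph{optimum} width from any connectivity function of bounded branch-width. This applies to the rank-width of graphs and to the branch-width of arbitrary matroids.
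\end{abstract}

\section{Introduction}\label{sec:intro}

A transduction builds one structure from another by means of logical formulas. Transductions into trees are especially useful, because whatever an automaton can check on the tree can then be expressed about the input. This rests on the following theorem, in which \MSO is monadic second-order logic and \CMSO is its extension by modular counting.

\begin{theorem}[{Backwards Translation Theorem~\cite[Theorem~1.40]{CE}}]\label{thm:back}
For an \MSO-transduction $\tau$ and an \MSO-sentence $\psi$, the class of inputs on which $\tau$ has an output satisfying $\psi$ is \MSO-definable. The same holds with \CMSO in all three places.
\end{theorem}

Boja\'nczyk and Pilipczuk transduced tree decompositions from graphs of bounded treewidth, and so proved that recognizability equals \CMSO-definability for these graphs~\cite{BP16}. They later obtained decompositions of optimum width~\cite{BP22}. The equality was extended to graphs of bounded linear clique-width~\cite{BGP} and to finitely representable matroids of bounded path-width~\cite{CGKKO}. For dense structures whose decompositions branch, a basic obstacle is that the nodes of the tree are sets rather than elements. For laminar set systems this was overcome with counting quantifiers in~\cite{Boj23,CGKKK}, and without them by Campbell and K\"ohler~\cite{CK}. Recently, Kalampakas~\cite{Kal} treated graphs of rank-width at most two. Siebertz~\cite{Sie} then used the theorem of Campbell and K\"ohler to transduce clique expressions of bounded width from all graphs of bounded clique-width.

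These results are cases of a conjecture of Boja\'nczyk~\cite{Boj23}, which concerns structures with relations of any arity and with predicates on sets. It says that if a class lies in the image of a \CMSO-transduction from trees, then it has \emph{definable tree decompositions}: there is a \CMSO-transduction from the class into trees which is undone by another \CMSO-transduction. In this paper we prove the conjecture, and our transduction into trees does not count.

\medskip
The central case is that of set systems. A \emph{set system} $(U,\cF)$, where $\cF\subseteq 2^U$, is modelled by the universe $U$ and a set predicate $\SET$ that holds for the members of $\cF$. For $X\subseteq U$, consider the matrix with a row for each $A\subseteq X$, a column for each $B\subseteq U\setminus X$, and entry $1$ exactly when $A\cup B\in\cF$. Its rank over $\mathbb F_2$ is denoted by $\rk(X)$. The \emph{hyper-rankwidth} of $(U,\cF)$ is the least $k$ for which some rooted binary tree with leaf set $U$ has $\rk(X)\le k$ whenever $X$ is the set of leaves below a node. A class of set systems lies in the image of a \CMSO-transduction from trees if and only if it has bounded hyper-rankwidth~\cite[Section~3]{Boj23}. Hence the hypothesis of our main theorem cannot be weakened.

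\begin{theorem}\label{thm:main}
For every $k$ there are a finite alphabet $\Gamma$, an \MSO-transduction $\tau$ from set systems to $\Gamma$-labelled rooted trees, and a \CMSO-formula $\Phi(X)$ such that the following hold.
\begin{enumerate}
\item Every set system of hyper-rankwidth at most $k$ has a $\tau$-image.
\item Every $\tau$-image $T$ of a set system $(U,\cF)$ has leaf set $U$, and $\cF=\{X\subseteq U: T\models\Phi(X)\}$.
\item If $(U,\cF)$ is laminar, then it has a $\tau$-image, and each of its $\tau$-images is a labelling of its laminar tree.
\end{enumerate}
\end{theorem}

Item (iii) is the main theorem of~\cite{CK}. In Section~\ref{sec:counting} we show that $\Phi$, unlike $\tau$, has to count.

The proof goes through a second theorem. A \emph{connectivity function} on $V$ is a symmetric submodular function $\lambda\colon 2^V\to\mathbb N$ with $\lambda(\emptyset)=0$. A transduction cannot arrange many indistinguishable elements into a binary tree, so we allow nodes with many children. The \emph{width} of a rooted tree with leaf set $V$ is the maximum of $\lambda(X)$, where $X$ consists of the leaves below a node or below a set of siblings. The least possible width is the branch-width of $\lambda$. If a tree attains it, then every binary refinement of the tree is an optimal branch decomposition.

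\begin{theorem}\label{thm:optimal}
For every $k$ there is an \MSO-transduction with the following property. Let $\lambda$ be a connectivity function on $V$ of branch-width at most $k$, given by the set predicates ``$\lambda(X)\le j$'' for $0\le j\le k$. Then the transduction has an output, and every output is a rooted tree with leaf set $V$ whose width equals the branch-width of $\lambda$.
\end{theorem}

We draw two groups of consequences. First, Theorem~\ref{thm:optimal} gives a counterpart of~\cite{BP22} for dense structures. Even for graphs this goes beyond the main theorem of~\cite{Sie}, which bounds the width of the output by some function of the width of the input.

\begin{corollary}\label{cor:optimal}
For every $k$, trees of optimum width can be \MSO-transduced from graphs of rank-width at most $k$, and from arbitrary matroids of branch-width at most $k$ given by their independent sets.
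\end{corollary}

Secondly, rank and hyper-rankwidth make sense over any vocabulary (see Section~\ref{sec:prelim}), and we obtain Boja\'nczyk's conjecture in full.

\begin{corollary}\label{cor:structures}
Items (i) and (ii) of Theorem~\ref{thm:main} hold for structures over any finite vocabulary of relations and set predicates, with one \CMSO-formula for each symbol. In particular, every class in the image of a \CMSO-transduction from trees has definable tree decompositions.
\end{corollary}

Following~\cite{Boj23}, call a class of structures \emph{recognizable} if its inverse image under every \CMSO-transduction from labelled trees is a recognizable, that is, \CMSO-definable, class of trees.

\begin{corollary}\label{cor:rec}
A class of structures of bounded hyper-rankwidth is recognizable if and only if it is \CMSO-definable. This applies to every class of matroids of bounded branch-width that are representable over a fixed finite field and given by their independent sets.
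\end{corollary}

Boja\'nczyk and Ohlmann~\cite{BO} proved the next statement for input graphs of bounded treewidth. They conjectured it for bounded clique-width and for structures beyond graphs.

\begin{corollary}\label{cor:decreasing}
Fix two vocabularies, a number $k$ and a function $g\colon\mathbb N\to\mathbb N$. Some \CMSO-transduction contains all pairs $(\mathbb A,\mathbb B)$ of structures over these vocabularies with a common universe such that $\mathbb A$ has hyper-rankwidth at most $k$ and $\rk_{\mathbb B}(X)\le g(\rk_{\mathbb A}(X))$ for all $X$.
\end{corollary}

Two difficulties separate set systems from graphs: the function $\rk$ need not be submodular, and the members of $\cF$ may be arbitrarily large. We deal with both by using the Hessian matrix of the generating polynomial of $\cF$, which leads to a connectivity function that is definable and equivalent to $\rk$.

Our proofs use neither Simon's factorization theorem nor any of the decomposition theorems above, but several ideas come from earlier work. The certificates in Section~\ref{sec:rep} are the alternating subtrees of~\cite{CK}. The solid sets of Section~\ref{sec:solid} are a form of the complements of the fully closed sets of Clark and Whittle~\cite{CW}. Kalampakas~\cite{Kal} and Siebertz~\cite{Sie} already use laminar families of such sets to reduce to linearly ordered pieces. Lemma~\ref{lem:torsobw} adapts the contraction of titanic sets from~\cite{HO}. Recovering a structure from a suitably labelled tree of bounded width is due to Boja\'nczyk and Ohlmann~\cite{BO}; we give a version in which the labels can be verified without counting.

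\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. Universes and ground sets are finite and non-empty. Two sets \emph{cross} if they intersect and neither contains the other. A \emph{chain to $A$} is a sequence $\emptyset=P_0\subsetneq\dots\subsetneq P_n=A$, and its \emph{increments} are the sets $P_t\setminus P_{t-1}$. When we intersect a chain with a set, we drop repetitions.

A \emph{decomposition} of $V$ is a family $\cL$ of non-empty, pairwise non-crossing subsets of $V$ that contains $V$ and all singletons. In other words, $(V,\cL)$ is a \emph{laminar} set system. Inclusion arranges $\cL$ into a rooted tree, its \emph{laminar tree}. We call the members of $\cL$ nodes and identify the leaves with the elements of $V$. An inner node $N$ has at least two children, and they partition $N$. A \emph{bundle} of $N$ is a union of children of $N$.

The \emph{width} of $\cL$ with respect to a function on $2^V$ is the largest value of the function on a node or a bundle. A decomposition is \emph{binary} if all inner nodes have two children. By adding bundles, any decomposition can be made binary without increasing its width.

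\subsection{Logic and transductions}

We use the conventions of~\cite{CK}. A vocabulary is a finite set of relation names and set predicate names. Trees are given by their descendant relation and unary predicates for the labels. An \emph{\MSO-transduction} is a composition of steps of four kinds. \emph{Colouring} guesses a fixed number of unary predicates. \emph{Copying} adds a fixed number of copies of each element, linked to the original. \emph{Filtering} discards the structures that violate an \MSO-sentence. \emph{Interpretation} restricts the universe and defines the output symbols by \MSO-formulas. In a \emph{\CMSO-transduction} the formulas may also test the size of a set modulo a constant.

An \MSO-formula $\phi(X,\bar P)$ \emph{defines} a family of sets in a structure if the family equals $\{X:\phi(X,\bar P)\}$ for some choice of the sets $\bar P$, the \emph{parameters}. When we call an object \emph{definable}, the formula depends only on the numerical constants in the discussion, while the parameters may depend on the structure. We often apply a formula inside each member $D$ of a definable family of disjoint sets, with parameters contained in $D$. This can be done for all $D$ at once, by taking the unions of the corresponding parameters.

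\subsection{Rank}

We treat elements as singleton sets. Let $\mathbb A$ be a structure with universe $U$, let $\phi(Z_1,\dots,Z_m)$ be a formula and let $X\subseteq U$. The matrix $M_\phi(X)$ has a row for each $m$-tuple $\bar A$ of subsets of $X$ and a column for each $m$-tuple $\bar B$ of subsets of $U\setminus X$. Its entry is the truth value of $\phi(A_1\cup B_1,\dots,A_m\cup B_m)$. The \emph{rank} $\rk_{\mathbb A}(X)$ is the largest $\mathbb F_2$-rank of $M_Q(X)$ over the symbols $Q$ of the vocabulary. The \emph{hyper-rankwidth} of $\mathbb A$ is the least width of a decomposition of $U$ with respect to $\rk_{\mathbb A}$. We need the following standard form of compositionality.

\begin{lemma}\label{lem:comp}
For every \CMSO-formula $\phi$, the number of distinct rows of $M_\phi(X)$ is bounded by a function of $\phi$ and $\rk_{\mathbb A}(X)$.
\end{lemma}
\begin{proof}
A symbol of the vocabulary gives at most $2^{\rk_{\mathbb A}(X)}$ distinct rows. Inclusion, being a singleton and the counting predicates give a constant number. The row of $\bar A$ for a Boolean combination is determined by its rows for the constituents. Its row for $\exists Z\,\psi$ is determined by the set of rows of $M_\psi(X)$ indexed by $(\bar A,A)$ with $A\subseteq X$. The lemma follows by induction.
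\end{proof}

\section{Transducing branch decompositions}\label{sec:branch}

In this section we prove Theorem~\ref{thm:optimal}. We fix $k$ and work with a class of functions that is closed under restriction to subsets. A \emph{cut function} on $V$ is a map $\lambda\colon2^V\to\mathbb N$ with $\lambda(\emptyset)=0$ such that, for all $X,Y\subseteq V$,
\begin{align}
\lambda(X)+\lambda(Y)&\ge\lambda(X\cap Y)+\lambda(X\cup Y),\tag{S}\\
\lambda(X)+\lambda(Y)&\ge\lambda(X\setminus Y)+\lambda(Y\setminus X).\tag{P}
\end{align}
Connectivity functions are cut functions, since for them (P) is (S) applied to $X$ and $V\setminus Y$. We call $\lambda(X)$ the \emph{order} of $X$. Each of $X\cap Y$, $X\cup Y$ and $X\setminus Y$ has order at most $\lambda(X)+\lambda(Y)$. We model $\lambda$ by set predicates $\ORD_0,\dots,\ORD_k$, where $\ORD_j(X)$ means $\lambda(X)\le j$.

For non-empty $Y\subseteq V$, let $\bw(Y)$ be the least width of a decomposition of $Y$. The \emph{linear width} $\lw(Y)$ is the least $w$ such that $Y$ has a linear ordering whose prefixes, including $Y$, all have order at most $w$. We put $\lw(\emptyset)=0$. The \emph{torso} at an inner node $N$ of a decomposition is the cut function $I\mapsto\lambda(\bigcup I)$ on the set of children of $N$.

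Call a class of cut functions \emph{tame} if a single \MSO-formula defines a decomposition of width at most $k$ in each of its members. Our goal is to show that the cut functions with $\bw(V)\le k$ form a tame class. We first show how to store information at the nodes of a definable decomposition, so that all its torsos can be treated at once. We then handle cut functions of bounded linear width, using lattices of minimum cuts. Finally, we reduce the general case to this one in $k+1$ rounds. No step increases the width.

\subsection{Representative elements}\label{sec:rep}

The next lemma reproves the theorem of~\cite{CK} with three colours and one additional copy of the universe, in place of $32$ and $16$. One copy is necessary, as a tree with an inner node has more nodes than leaves.

\begin{lemma}\label{lem:rep}
In a laminar set system $(V,\cL)$, an injection $\rep$ from the inner nodes to $V$ is definable with three parameters. Consequently, the laminar tree is obtained by an \MSO-transduction.
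\end{lemma}
\begin{proof}
Let $A\subseteq V$. Call a leaf \emph{$A$-winning} if it belongs to $A$, and an inner node \emph{$A$-winning} if one of its children is not. All other nodes are \emph{$A$-losing}.

We first express this in \MSO. Let $B\subseteq V$. A node meeting $B$ is \emph{positive} if it is a leaf in $A$, or an inner node with exactly one child meeting $B$. It is \emph{negative} if it is a leaf outside $A$, or an inner node all of whose children meet $B$. A non-empty $B\subseteq N$ is a \emph{certificate} for the node $N$ if every node contained in $N$ that meets $B$ has a sign, and its children meeting $B$ have the opposite sign. By induction from the leaves, the positive nodes of a certificate are winning and the negative ones are losing. Every node has a certificate: descend from it to one losing child of each winning node and to all children of each losing node, and collect the leaves. Thus $N$ is $A$-winning if and only if it is positive in some certificate.

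Now choose a first and a second child of every inner node. Give the root the state $(1,1)$ and assign states downwards as follows.
\[
\begin{array}{c|c|c}
\text{node}&\text{first child}&\text{other children}\\\hline
(1,1)&(0,1)&(1,0)\\
(1,0)&(0,1)&(1,1)\\
(0,1)&(1,0)&(1,1)
\end{array}
\]
For $i\in[2]$ let $A_i$ be the set of leaves whose state has $i$-th coordinate $1$. By induction, a node is $A_i$-winning exactly when its $i$-th coordinate is $1$. Hence the first child of $N$ is its unique $A_1$-losing child if $N$ is $A_1$-winning, and its unique $A_2$-losing child otherwise.

Let $\rep(N)$ be the leaf reached from the second child of $N$ by following first children, and let $A_3$ be the image of $\rep$. Then $u=\rep(N)$ if and only if $u\in A_3$ and the smallest node that contains $u$ and is not a first child is a child of $N$. So $\rep$ is injective and definable.

The transduction guesses $A_1,A_2,A_3$, checks that they define an injection, and copies the universe once. The copy of $\rep(N)$ stands for the inner node $N$, and inclusion gives the descendant relation.
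\end{proof}

\begin{lemma}\label{lem:torsos}
Let $\cC'$ be tame. If the members of a class $\cC$ have definable decompositions whose torsos all lie in $\cC'$, then $\cC$ is tame.
\end{lemma}
\begin{proof}
Let $\cL$ be such a decomposition. The formula for $\cC'$ can be evaluated in the torso at $N$ by letting its variables range over the children and the bundles of $N$. Each node has at most one parent, so the parameters for all torsos together form a bounded number of subfamilies of $\cL$. By Lemma~\ref{lem:rep}, a subfamily is coded by two subsets of $V$: its leaves and the representatives of its inner nodes. We can therefore define the family of all $\bigcup I$, where $I$ is a node in the decomposition of some torso. For $|V|\ge2$ this is a decomposition of $V$. Each of its bundles comes from a bundle in the decomposition of a torso, so its width is at most $k$. The case $|V|=1$ needs no torsos; we apply the lemma only to classes with $\bw(V)\le k$, and regard this as part of the hypothesis.
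\end{proof}

\subsection{Tight sets}

A non-empty set $Z\subseteq Y$ is a \emph{piece} of $Y$ if $\lambda(X\cap Z)\le\lambda(X)$ for all $X\subseteq Y$. In this case $Y'\cap Z$ is a piece of $Y'$ for every $Y'\subseteq Y$ that meets $Z$. Intersecting a binary decomposition of $Y$ with $Z$ shows that $\bw(Z)\le\bw(Y)$.

Let $L,M\subseteq V$ be disjoint. Put $f(Z)=\lambda(L\cup Z)$ for $Z\subseteq M$, and let $\mu$ be the minimum of $f$. A set $K\subseteq M$ is \emph{tight} for $(L,M)$ if $f(K)=\mu$ or $K\in\{\emptyset,M\}$. By (S), the minimizers of $f$ are closed under union and intersection, and hence so are the tight sets. Write $x\preceq y$ if every tight set containing $y$ contains $x$. The equivalence classes of this quasi-order are the \emph{cells}. They form a poset, and the tight sets are exactly the unions of its down-sets.

\begin{lemma}\label{lem:tight}
Let $K$ be tight and $Z\subseteq M$. Then $\lambda(Z\cap K)\le\lambda(Z)$. If $D$ is a cell disjoint from $K$ such that $K\cup D$ is tight, then moreover
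\begin{enumerate}
\item $D$ is a piece of $M$,
\item $f(K\cup(Z\cap D))\le f(Z)$, and
\item $f(K\cup Y)>\mu$ whenever $\emptyset\ne Y\subsetneq D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every tight $K$ and every $Z\subseteq M$ we have
\[
f(Z\cap K),\ f(Z\cup K)\le f(Z)\qquad\text{and}\qquad\lambda(Z\cap K),\ \lambda(Z\setminus K)\le\lambda(Z).
\]
This is trivial for $K\in\{\emptyset,M\}$. If $f(K)=\mu$, the first two inequalities follow from the submodularity of $f$. The last two follow from (S) and (P) for $Z$ and $L\cup K$, as $f(K\cup Z)\ge\mu$ and $f(K\setminus Z)\ge\mu$. Now (i) and (ii) follow from
\[
Z\cap D=(Z\cap(K\cup D))\setminus K\qquad\text{and}\qquad K\cup(Z\cap D)=(Z\cup K)\cap(K\cup D).
\]
Item (iii) holds because no tight set splits a cell.
\end{proof}

An \emph{$r$-matching} in a poset consists of elements $x_i<y_i$, for $i\in[r]$, such that elements with different indices are incomparable.

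\begin{lemma}\label{lem:matching}
The poset of cells has no $r$-matching with $r\ge2\mu+2$.
\end{lemma}
\begin{proof}
Let $D_i<D_i'$, for $i\in[r]$, be a matching with $r\ge2$. Let $Q$ be the smallest tight set containing $Y=D_1'\cup\dots\cup D_r'$, and let $I_i$ be the union of the cells $D\subseteq Q$ with $D\ge D_i$. Such a cell lies below $D_i'$ and below no other $D_j'$, so the sets $I_i$ are disjoint. They are upward closed in $Q$. Put $K=Q\setminus\bigcup_iI_i$. Each $K\cup I_i$ is tight and differs from $\emptyset$ and $M$, so it minimizes $f$. Taking unions and intersections, we see that the non-negative submodular function $g(Z)=f(K\cup Z)-\mu$ vanishes on all unions of sets $I_i$, including the empty one.

Let $J=I_2\cup\dots\cup I_r$. For $Z\subseteq I_1\cup J$, submodularity with $I_1$ and then with $J$ gives
\[
g(Z)\ge g(Z\cap I_1)+g(Z\cup I_1)\ge g(Z\cap I_1)+g(Z\cap J).
\]
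Repeating this with the other indices yields $g(Y)\ge\sum_ig(D_i')\ge r$, because $K\cup D_i'$ misses $D_i$ and so is not tight. On the other hand, $Q$ and $Q\setminus Y$ both minimize $f$, so $g(Y)\le\lambda(Y)\le f(Q)+f(Q\setminus Y)=2\mu$. Hence $r\le2\mu$.
\end{proof}

\begin{lemma}\label{lem:poset}
For fixed $r\ge1$, every finite poset $\Pi$ without an $r$-matching has a definable chain to $\Pi$ that consists of down-sets and whose increments are antichains.
\end{lemma}
\begin{proof}
If $r=1$, then $\Pi$ is an antichain. Let $r>1$, and let $c_1<\dots<c_n$ be a longest increasing sequence in $\Pi$, whose set of elements we take as a parameter. Put $K_i=\{x:x\le c_i\}$. For $i<n$ let $S_i=K_{i+1}\setminus(K_i\cup\{c_{i+1}\})$, and let $S_n=\Pi\setminus K_n$. As the sequence is longest, $K_1=\{c_1\}$ and all elements of $S_i$ are incomparable with $c_i$.

Let $R_1=\emptyset$ and $R_i=\{x\in S_i:x\not>c_{i-1}\}$ for $i>1$. Then $S_i\setminus R_i$ is an antichain, since two comparable elements of it could replace $c_i$ in the sequence. The elements of $R_i$ are incomparable with both $c_{i-1}$ and $c_i$, so $R_i$ has no $(r-1)$-matching. We apply the induction hypothesis to all the disjoint sets $R_i$ at once. Both $K_i\cup R_i$ and $K_i\cup S_i$ are down-sets. The required chain consists of $\emptyset$, the sets $K_i\cup C$ with $C$ in the chain to $R_i$, and the sets $K_i\cup S_i$.
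\end{proof}

\subsection{Bounded linear width}

A set has \emph{level} $0$ if it is a singleton of order at most $k$. A non-empty set $Y$ has \emph{level at most $h+1$} if some chain to $Y$ consists of sets of order at most $k$ and has increments of level at most $h$. Level at most $h$ implies level at most $h+1$. By induction on $h$, a piece of a set of level at most $h$ again has level at most $h$: intersect the chain with the piece.

\begin{lemma}\label{lem:level}
If $\bw(V)\le k$ and $\lw(V)\le w$, then $V$ has level at most $3(w+1)$.
\end{lemma}
\begin{proof}
We prove the following statement for $i=w+1,\dots,0$. The lemma is the case $i=0$, $L=\emptyset$, $A=V$.
\begin{quote}
Let $L,A$ be disjoint. Suppose that $A$ has an ordering with $\lambda(L\cup P)\le w$ for every prefix $P$, and that $\lambda(L\cup Z)\ge i$ whenever $\emptyset\ne Z\subsetneq A$. Then every non-empty $Y\subseteq A$ with $\bw(Y)\le k$ has level at most $3(w+1-i)$.
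\end{quote}
This is clear if $|A|\le1$. Otherwise $i\le w$, and we put $h=3(w-i)$. Let $a$ and $b$ be the first and last elements of $A$, and let $M=A\setminus\{a,b\}$. Take a maximal chain of tight sets for $(L\cup\{a\},M)$, and note that $\mu\ge i$. If $K$ and $K\cup D$ are consecutive in this chain, with increment $D$, then $D$ is a cell. By Lemma~\ref{lem:tight}(ii) and (iii), the pair $(L\cup\{a\}\cup K,D)$ with the induced ordering satisfies the hypothesis for $i+1$.

Suppose first that $Y\subseteq M$. By Lemma~\ref{lem:tight}, the sets $Y\cap K$ have order at most $k$, and the non-empty sets $Y\cap D$ are pieces of $Y$. These have $\bw(Y\cap D)\le k$, and so level at most $h$ by induction. Thus $Y$ has level at most $h+1$.

Suppose next that $Y$ contains some $u\in\{a,b\}$. In a binary decomposition of $Y$ of width at most $k$, the nodes containing $u$ form, together with $\emptyset$, a chain to $Y$. Its increments are $\{u\}$ and nodes avoiding $u$. Hence $Y$ has level at most $h+2$ if it contains just one of $a,b$, and therefore at most $h+3$ if it contains both.
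\end{proof}

\begin{lemma}\label{lem:leveltame}
For every $h$, the cut functions whose ground set has level at most $h$ form a tame class.
\end{lemma}
\begin{proof}
The case $h=0$ is trivial. We assume the lemma for $h$ and prove it for $h+1$.

Let $L,A$ be disjoint with $A\neq\emptyset$. A \emph{layout} of $(L,A)$ is a chain to $A$ whose members $C$ satisfy $\lambda(L\cup C)\le k$, together with a decomposition of width at most $k$ of each increment. If also $\lambda(C)\le k$ for all members $C$, then the non-empty sets in the layout form a decomposition of $A$ of width at most $k$.

Call $(L,A)$ \emph{$i$-admissible} if $\lambda(L\cup Z)\ge i$ whenever $\emptyset\ne Z\subsetneq A$, and there is a chain $P_0,\dots,P_n$ to $A$ with $\lambda(L\cup P_t)\le k$ for all $t$ whose increments have level at most $h$. If $V$ has level at most $h+1$, then $(\emptyset,V)$ is $0$-admissible. It therefore suffices to prove, for $i=k+1,\dots,0$, that every $i$-admissible pair has a layout that is definable from $L$, $A$ and parameters contained in $A$.

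If $n\le2$, we take $P_1$ as a parameter and use the lemma for $h$. This covers $i=k+1$, where $n=1$. So let $n\ge3$. We take $P_1$ and $M=P_{n-1}\setminus P_1$ as parameters and consider the tight sets for $(L\cup P_1,M)$. We have $i\le\mu\le k$, and $f(K)\le k$ for all tight $K$. In particular, the tight sets and the poset of cells are definable. Let $D$ be a cell and $K$ a tight set disjoint from $D$ with $K\cup D$ tight. By Lemma~\ref{lem:tight}, the sets $P_t\cap D$ witness that
\begin{equation}\label{eq:adm}
(L\cup P_1\cup K,\ D)\text{ is $(i+1)$-admissible.}
\end{equation}
By Lemmas~\ref{lem:matching} and~\ref{lem:poset}, there is a definable chain of tight sets to $M$ whose increments are unions of pairwise incomparable cells. Consider an increment $E$ following the tight set $K$, and put $L'=L\cup P_1\cup K$. For every union $Y$ of cells in $E$, the set $K\cup Y$ is tight, so $\lambda(L'\cup Y)\le k$. Call a set $Y\subseteq E$ \emph{bad} if $\lambda(L'\cup Y)\le k<\lambda(Y)$.

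\begin{claim}\label{claim:exceptional}
We can declare at most $k+1$ cells in $E$ \emph{exceptional} so that no subset of an unexceptional cell and no union of unexceptional cells is bad.
\end{claim}
\begin{claimproof}
Two disjoint bad sets $Y,Y'$ would violate (P) for $L'\cup Y$ and $L'\cup Y'$. So it suffices to declare exceptional the cells that meet one bad set. If some cell contains a bad set, or if no union of cells is bad, we are done. Otherwise let $Y=D_1\cup\dots\cup D_r$ be a minimal bad union of cells. Then $\lambda(Y)>k\ge\lambda(Y\setminus D_t)$ for all $t$. By (S), the order of $D_1\cup\dots\cup D_t$ increases strictly with $t$. Hence $r-1\le\lambda(Y\setminus D_r)\le k$.
\end{claimproof}

Let $E'$ be the union of the unexceptional cells. For each cell $D\subseteq E'$, induction and~\eqref{eq:adm} give a layout of $(L',D)$. No member of its chain is bad, so it yields a decomposition of $D$ of width at most $k$. Since no union of unexceptional cells is bad, these decompositions and the set $E'$ form a decomposition of $E'$ of width at most $k$, provided that $E'\ne\emptyset$.

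We form a layout of $(L',E)$ as follows. Its first increment is $E'$, if non-empty. Then come the exceptional cells $D_1,D_2,\dots$ in some order. For $D_t$ we insert the layout of $(L'\cup E'\cup D_1\cup\dots\cup D_{t-1},D_t)$ given by induction and~\eqref{eq:adm}.

Finally, we concatenate the increment $P_1$, the layouts for all $E$, and the increment $A\setminus P_{n-1}$. The first and the last of these are decomposed by the lemma for $h$. The result is a layout of $(L,A)$. It is definable, because $k+1$ parameters specify the exceptional cells and their order for all $E$ at once, and the induction hypothesis is applied once to each of the disjoint cells.
\end{proof}

\subsection{Solid sets}\label{sec:solid}

We now describe one round of the reduction to bounded linear width. In this subsection we fix $0\le j\le k$, a number $s$, and a cut function on $W$ such that
\begin{equation}\label{eq:round}
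\bw(W)\le k,\quad\text{and}\quad\lw(Z)\le s\text{ for every $Z\subseteq W$ of order less than $j$.}
\end{equation}
A subset of $W$ is \emph{thin} if it is empty or has order less than $j$. It is \emph{light} if it is contained in a union of three thin sets, and \emph{heavy} otherwise. Supersets of heavy sets are heavy, and heavy sets have order at least $j$. A set $S$ is \emph{solid} if it is heavy, has order $j$, and has no non-empty thin subset $Z$ with $\lambda(S\setminus Z)\le j$.

\begin{lemma}\label{lem:solid}
Let $S$ be solid and $Y\subseteq W$.
\begin{enumerate}
\item $\lambda(Y\cap R)\le\lambda(Y)$ for every heavy set $R$ of order at most $j$.
\item If $S\subseteq Y$, the set $Z$ is thin and $\lambda(Y\setminus Z)\le j$, then $Z\cap S=\emptyset$.
\item If $Y$ is heavy, $\lambda(Y)\le j$ and $Y$ meets $S$, then $\lambda(Y\cup S)\le j$.
\item If $\lambda(Y)\le j$ and $S\not\subseteq Y$, then $\lambda(Y\setminus S)\le j$.
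\item The union of two intersecting solid sets is solid.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) follows from (S), as $\lambda(Y\cup R)\ge j$.

(ii) By (i), the set $Z\cap S$ is thin and $S\setminus Z=S\cap(Y\setminus Z)$ has order at most $j$. As $S$ is solid, $Z\cap S$ is empty.

(iii) Suppose that $Y\cap S$ is thin. Then $\lambda(S\setminus Y)>j$, so $Y\setminus S$ is thin by (P). This makes $Y$ light, a contradiction. Hence $\lambda(Y\cap S)\ge j$, and (S) applies.

(iv) By (i) we have $\lambda(S\cap Y)\le j$, so the non-empty set $S\setminus Y$ is not thin. Now apply (P).

(v) follows from (iii) and (ii).
\end{proof}

Let $\cL_W$ consist of $W$, the singletons, and the solid sets that cross no solid set. This is a decomposition of $W$, definable without parameters. Fix an inner node $N$ of $\cL_W$. Every child of $N$ is a singleton or solid, and neither $N$ nor any of its children crosses a solid set.

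\begin{lemma}\label{lem:torsobw}
The torso at $N$ has a decomposition of width at most $k$.
\end{lemma}
\begin{proof}
Take a binary decomposition of $W$ of width at most $k$ and intersect its nodes with $N$. Either $N=W$ or $N$ is solid, so by Lemma~\ref{lem:solid}(i) no order increases. We obtain a binary tree with a possibly empty set $Y_u$ of order at most $k$ at each node $u$. The root carries $N$, and an inner node carries the disjoint union of the sets at its children.

We process the solid children $S$ of $N$ one by one. We maintain the properties above, and also that the non-empty sets at the leaves are the processed children and singletons. Let $t$ be a lowest node such that $Y_t\cap S$ is contained in no thin set. Such a node exists because $S$ is heavy.

If $u$ is $t$ or an ancestor of $t$, then $Y_u\cap S$ is not thin, so $\lambda(Y_u\cup S)\le k$ by (S). We claim that $\lambda(Y_u\setminus S)\le k$ whenever $u$ is not a proper ancestor of $t$. If $u=t$ is a leaf, then $Y_u$ is a singleton in $S$, and the claim is clear. In the other cases it suffices, by (P), to show that $S\setminus Y_u$ is not thin. If $u$ is incomparable with $t$, this holds because $S\setminus Y_u\supseteq Y_t\cap S$. If $t$ is an inner node and $u$ is $t$ or lies below it, then $Y_u\cap S$ is covered by two thin sets by the choice of $t$. As $S$ is heavy, $S\setminus Y_u$ is again not thin.

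Replace $Y_u$ by $Y_u\cup S$ at the proper ancestors of $t$, and by $Y_u\setminus S$ at all other nodes. Directly above $t$, insert a node carrying $Y_t\cup S$, whose second child is a new leaf carrying $S$. This preserves all the properties. Once all solid children are processed, the non-empty sets $Y_u$ give a binary decomposition of the torso of width at most $k$.
\end{proof}

For a bundle $X$ of $N$, let $\lw_N(X)$ be the linear width, in the torso at $N$, of the set of children contained in $X$.

\begin{lemma}\label{lem:torsolw}
Every bundle $X\subsetneq N$ of order at most $j$ satisfies $\lw_N(X)\le s+5j$.
\end{lemma}
\begin{proof}
All bundles in this proof are bundles of $N$. If $Z\subseteq X$ are bundles with $\lambda(X\setminus Z)\le j$, then concatenating orderings gives
\begin{equation}\label{eq:concat}
\lw_N(X)\le\max\{\lw_N(X\setminus Z),\ j+\lw_N(Z)\}.
\end{equation}
Call a bundle \emph{plain} if it has order at most $j$ and each of its solid subsets lies within a child of $N$. A light bundle has no solid subset. So it consists of singleton children, and it is plain if its order is at most $j$.

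\begin{claim}\label{claim:plain}
Every plain bundle $X$ satisfies $\lw_N(X)\le s+4j$.
\end{claim}
\begin{claimproof}
We use induction on $|X|$. Suppose that $X$ is covered by three thin sets. Concatenate the orderings of these sets given by~\eqref{eq:round}, skipping repeated elements. The prefixes have order at most $s+2j$, so their intersections with $X$ have order at most $s+3j$. If $X$ is solid, then it is a single child and $\lw_N(X)=j$.

Otherwise $X$ is heavy and not solid, so it has a non-empty thin subset $Z$ with $\lambda(X\setminus Z)\le j$. By Lemma~\ref{lem:solid}(ii), $Z$ avoids all solid children. Thus $Z$ is a bundle with $\lw_N(Z)=\lw(Z)\le s$, and $X\setminus Z$ is plain. Apply induction and~\eqref{eq:concat}.
\end{claimproof}

\begin{claim}\label{claim:peel}
Every non-empty bundle $X\subsetneq N$ of order at most $j$ contains a non-empty plain bundle $Z$ with $\lambda(X\setminus Z)\le j$.
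\end{claim}
\begin{claimproof}
Choose a minimal non-empty bundle $Z\subseteq X$ such that $Z$ and $C=X\setminus Z$ both have order at most $j$. The set $X$ itself is a candidate. If $Z$ is plain, we are done. If $C$ is non-empty and light, then $C$ is as required. So assume that $Z$ is not plain and that $C$ is empty or heavy.

Let $S$ be maximal among the solid subsets of $Z$ that lie within no child of $N$. As $S\subsetneq N$, we have $S\notin\cL_W$. Hence $S$ crosses a solid set $S'$. The set $S'$ meets $N$, does not contain $N$ and does not cross $N$, so $S'\subseteq N$. A child containing $S'$ would cross $S$. Therefore every child that meets $S'$ is contained in $S'$, and $S'$ is a bundle. By Lemma~\ref{lem:solid}(v) and the maximality of $S$, we have $S'\not\subseteq Z$. So $Z\cap S'$ and $Z\setminus S'$ are non-empty bundles, and they have order at most $j$ by Lemma~\ref{lem:solid}(i) and (iv).

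If $S'$ avoids $C$, then $S'\not\subseteq X$. So $X\setminus(Z\cap S')=X\setminus S'$ has order at most $j$ by Lemma~\ref{lem:solid}(iv). If $S'$ meets $C$, then $C$ is heavy, and $C\cup S'$ has order at most $j$ by Lemma~\ref{lem:solid}(iii). So $X\setminus(Z\setminus S')=X\cap(C\cup S')$ has order at most $j$ by Lemma~\ref{lem:solid}(i). Either case contradicts the minimality of $Z$.
\end{claimproof}

The lemma follows from the two claims and~\eqref{eq:concat} by induction on $|X|$.
\end{proof}

\subsection{The transduction}

We prove Theorem~\ref{thm:optimal} in the following form.

\begin{theorem}\label{thm:tame}
The class of all cut functions with $\bw(V)\le k$ is tame.
\end{theorem}
\begin{proof}
Put $s_0=0$ and $s_{j+1}=s_j+5j$. Let $\cC_j$ be the class of cut functions with $\bw(V)\le k$ in which every $X\subsetneq V$ of order less than $j$ has $\lw(X)\le s_j$. We show that $\cC_j$ is tame for $j=k+1,\dots,0$. The theorem is the case $j=0$.

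Consider a member of $\cC_j$. We may assume that $|V|\ge2$. Let $V_1,V_2$ be the children of the root in a binary decomposition of width at most $k$. If $j=k+1$, then $V_1$ and $V_2$ have linear width at most $s_{k+1}$. Hence $\lw(V)\le s_{k+1}+k$, and Lemmas~\ref{lem:level} and~\ref{lem:leveltame} apply.

If $j\le k$, then the restrictions of $\lambda$ to $V_1$ and to $V_2$ satisfy~\eqref{eq:round} with $s=s_j$. The decomposition $\{V\}\cup\cL_{V_1}\cup\cL_{V_2}$ is definable with the parameter $V_1$. All its torsos lie in $\cC_{j+1}$. This is clear for the two-element torso at the root, and follows from Lemmas~\ref{lem:torsobw} and~\ref{lem:torsolw} for the others. By Lemma~\ref{lem:torsos}, $\cC_j$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
For $\ell\le k$, let $\phi_\ell$ be the formula given by Theorem~\ref{thm:tame} with $\ell$ in place of $k$. That given parameters make $\phi_\ell$ define a decomposition of width at most $\ell$ is expressible in \MSO. Such parameters exist exactly when the branch-width is at most $\ell$. The transduction guesses parameters and checks that they work for the least $\ell$ for which any do. It then applies Lemma~\ref{lem:rep} to the decomposition.
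\end{proof}

\section{Transducing trees from set systems}\label{sec:sets}

We now prove Theorem~\ref{thm:main}. We first replace the rank by a definable connectivity function, to which Theorem~\ref{thm:tame} applies. We then write the set system into labels on the resulting tree.

It costs nothing to treat a set predicate $\cF$ of any fixed arity $m$. Put $\widehat X=X\times[m]$, and identify a tuple $(Z_1,\dots,Z_m)$ with the set $\bigcup_iZ_i\times\{i\}$. Then $\cF$ is a family of subsets of $\widehat U$. For $A,A'\subseteq\widehat X$, write $A\sim_XA'$ if
\[
A\cup B\in\cF\iff A'\cup B\in\cF\qquad\text{for all }B\subseteq\widehat U\setminus\widehat X.
\]
This equivalence relation has at most $2^{\rk_\cF(X)}$ classes.

\subsection{A definable connectivity function}

Take a variable $x_e$ for each $e\in\widehat U$, and write $x^A=\prod_{e\in A}x_e$. Over $\mathbb F_2$, consider the polynomial $p=\sum_{A\in\cF}x^A$ and its Hessian $H_\cF=(\partial_e\partial_{e'}p)_{e,e'\in\widehat U}$. Define
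\[
\lambda_\cF(X)=\rank H_\cF[\widehat X,\widehat U\setminus\widehat X],
\]
where the rank is taken over the field of rational functions. The ranks of the submatrices of any matrix $H$ over a field satisfy
\[
\rank H[A,B]+\rank H[A',B']\ge\rank H[A\cap A',B\cup B']+\rank H[A\cup A',B\cap B'],
\]
see~\cite[Section~6]{OS}. As $H_\cF$ is symmetric, $\lambda_\cF$ is a connectivity function.

\begin{lemma}\label{lem:jacobian}
Let finitely many multilinear polynomials over a field $\mathbb K$ span a $\mathbb K$-space of dimension $r$, and let their Jacobian matrix have rank $d$. Then $r\le2^d$.
\end{lemma}
\begin{proof}
The rank of the Jacobian depends only on the span. Fix a monomial order, and choose a monic basis $f_1,\dots,f_r$ with distinct leading monomials $x^{A_1},\dots,x^{A_r}$. Let $d'$ be the rank over $\mathbb K$ of the incidence matrix of $A_1,\dots,A_r$. The rows of this $0/1$-matrix are distinct and are determined by $d'$ columns, so $r\le2^{d'}$.

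Choose a non-singular $d'\times d'$ submatrix of it, with row set $I$ and column set $E$. All monomials of $x_e\partial_ef_i$ are at most $x^{A_i}$, and the coefficient of $x^{A_i}$ is $1$ if $e\in A_i$ and $0$ otherwise. Hence the coefficient of $\prod_{i\in I}x^{A_i}$ in $\det(x_e\partial_ef_i)_{i\in I,e\in E}$ is the determinant of the chosen submatrix. It is non-zero, so $d\ge d'$.
\end{proof}

\begin{lemma}\label{lem:hessian}
For all $X\subseteq U$ we have $\lambda_\cF(X)\le\rk_\cF(X)\le2^{2^{\lambda_\cF(X)}}$.
\end{lemma}
\begin{proof}
Let $r=\rk_\cF(X)$. A rank factorization gives $p=\sum_{i=1}^rf_ig_i$. Here the $f_i$ are linearly independent multilinear polynomials in the variables of $\widehat X$, and the $g_i$ are such polynomials in the other variables. The entries of $H_\cF[\widehat X,\widehat U\setminus\widehat X]$ are $\sum_i\partial_ef_i\cdot\partial_{e'}g_i$, so its rank is at most $r$.

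Let $d$ be the rank of the Jacobian of $f_1,\dots,f_r$. By Lemma~\ref{lem:jacobian}, $r\le2^d$. The $g_i$ remain independent over $\mathbb K=\mathbb F_2(x_e:e\in\widehat X)$. So the polynomials $\partial_ep=\sum_i(\partial_ef_i)g_i$, for $e\in\widehat X$, span a $\mathbb K$-space of dimension $d$. They are multilinear in the variables outside $\widehat X$, and their Jacobian with respect to these variables is $H_\cF[\widehat X,\widehat U\setminus\widehat X]$. A second application of Lemma~\ref{lem:jacobian} gives $d\le2^{\lambda_\cF(X)}$.
\end{proof}

The entries of $H_\cF$ are sums over exponentially many sets, which a formula cannot evaluate directly. This problem disappears when the members of $\cF$ are small.

\begin{lemma}\label{lem:small}
For all $m$, $b$ and $j$, one \MSO-formula expresses $\lambda_\cF(X)\le j$ for all $m$-ary predicates $\cF$ whose members have size at most $b$.
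\end{lemma}
\begin{proof}
A minor of $H_\cF$ with $j+1$ rows has degree at most $b(j+1)$. Suppose that it is non-zero. Choose $W\subseteq U$ with $|W|\le(b+2)(j+1)$ such that $\widehat W$ contains its row and column indices and the variables of one of its monomials. The minor stays non-zero when the variables outside $\widehat W$ are set to $0$. It then becomes the corresponding minor for the predicate $\cF_W=\{A\in\cF:A\subseteq\widehat W\}$ on $W$. Conversely, a minor that is non-zero for $\cF_W$ is non-zero for $\cF$.

Hence $\lambda_\cF(X)>j$ if and only if $\lambda_{\cF_W}(X\cap W)>j$ for some $W$ of at most this size. Up to isomorphism there are finitely many such triples $(W,\cF_W,X\cap W)$, and the formula lists them.
\end{proof}

We now show that, under bounded hyper-rankwidth, a definable predicate with small members carries the same information about ranks as $\cF$.

\begin{lemma}\label{lem:decomposition}
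For all $k$ and $m$ there is $q$ such that every $m$-ary set predicate $\cF$ of hyper-rankwidth at most $k$ has a definable decomposition in which $\sim_X$ has at most $q$ classes for every node or bundle $X$.
\end{lemma}
\begin{proof}
Fix a binary decomposition $\mathcal B$ of width at most $k$ with respect to $\rk_\cF$. Put $c=2^{2^{2k}}$ and $d=c+1$. Let $\cF^*$ be the binary set predicate on $U$ that holds for $(A,B)$ if $|A|,|B|\le d$ and no set $Y$ with $A\subseteq Y\subseteq U\setminus B$ has $\rk_\cF(Y)\le c$.

The condition $\rk_\cF(Y)\le c$ says that all $d\times d$ submatrices of the matrix of $\cF$ at $Y$ are singular. This is expressible in \MSO, so $\cF^*$ is definable without parameters. By Lemma~\ref{lem:small}, so is each predicate $\lambda_{\cF^*}(X)\le j$. By Lemmas~\ref{lem:comp} and~\ref{lem:hessian}, the width of $\mathcal B$ with respect to $\lambda_{\cF^*}$ is at most some $k^*$ depending only on $k$ and $m$. Theorem~\ref{thm:tame} now gives a definable decomposition of width at most $k^*$ with respect to $\lambda_{\cF^*}$. It remains to bound its width with respect to $\rk_\cF$. Put $t=d+2k$.

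\begin{claim}\label{claim:witness}
If $\lambda_\cF(X)\ge4^nt$, then $\rk_{\cF^*}(X)\ge n$.
\end{claim}
\begin{claimproof}
The function $\nu(Y)=\lambda_\cF(X\cap Y)$ is subadditive, and it is at most $k<t$ on singletons. Choose successively nodes $Y_n\supseteq\dots\supseteq Y_0$ of $\mathcal B$ such that $Y_i$ is minimal with $\nu(Y_i)\ge4^it$. Then $Y_i$ has two children, so $\nu(Y_i)<2\cdot4^it$. For $i\in[n]$, the disjoint sets $P_i=Y_i\setminus Y_{i-1}$ satisfy
\[
\nu(P_i)\ge\nu(Y_i)-\nu(Y_{i-1})\ge t\qquad\text{and}\qquad\lambda_\cF(P_i)\le2k.
\]
In particular $\rk_\cF(P_i)\le c$ by Lemma~\ref{lem:hessian}. The complement of $X\cap P_i$ is the union of $P_i\setminus X$ and $U\setminus P_i$, so
\[
\rank H_\cF\big[\widehat{X\cap P_i},\ \widehat{P_i\setminus X}\big]\ge\nu(P_i)-\lambda_\cF(P_i)\ge d.
\]
Hence there are $A_i\subseteq X\cap P_i$ and $B_i\subseteq P_i\setminus X$, each of size at most $d$, with $\rank H_\cF[\widehat A_i,\widehat B_i]\ge d$. Every $Y$ with $A_i\subseteq Y\subseteq U\setminus B_i$ has $\rk_\cF(Y)\ge\lambda_\cF(Y)\ge d$, so $(A_i,B_i)\in\cF^*$. For $i\ne j$, the set $P_i$ shows that $(A_i,B_j)\notin\cF^*$. Thus the rows $(A_i,\emptyset)$ and the columns $(\emptyset,B_j)$ form an $n\times n$ identity submatrix of the matrix of $\cF^*$ at $X$.
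\end{claimproof}

Let $X$ be a node or a bundle of the definable decomposition. Lemma~\ref{lem:hessian} for $\cF^*$ bounds $\rk_{\cF^*}(X)$ in terms of $k^*$. Claim~\ref{claim:witness} then bounds $\lambda_\cF(X)$, and Lemma~\ref{lem:hessian} for $\cF$ bounds $\rk_\cF(X)$.
\end{proof}

\subsection{The labelling}

A node may have many children, and we need a finite description of how their classes combine. The next lemma provides it. Results of this kind are due to Szegedy~\cite{Sze} and to Boja\'nczyk and Ohlmann~\cite{BO}. We include a short proof based on a classical argument of Bochert~\cite{Boc}.

Suppose that a set $C$ is partitioned into \emph{groups}. Two assignments $z,z'\in[q]^C$ are \emph{similar} if, for every group and every letter in $[q]$, the numbers of occurrences of the letter in the group under $z$ and $z'$ are equal, or are both at least $q$ and congruent modulo $q!$.

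\begin{lemma}\label{lem:symmetric}
For every $q$ there is $b$ with the following property. Let $\delta$ be a function on $[q]^C$. For $I\subseteq C$, call $y,y'\in[q]^I$ equivalent if $\delta(y,v)=\delta(y',v)$ for all $v\in[q]^{C\setminus I}$. Suppose that for every $I$ there are at most $q$ classes. Then:
\begin{enumerate}
\item $C$ has a partition into at most $b$ groups such that $\delta$ is invariant under transpositions within a group;
\item for every partition with this invariance, $\delta$ agrees on similar assignments.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Choose $n$ with $\lceil n/2\rceil!>q^{q^2n}$. We show that every $I\subseteq C$ of size $n$ supports a $3$-cycle that leaves $\delta$ invariant. Let $\delta_I\colon[q]^I\to[q]$ number the classes, and let $G$ be the group of permutations of $I$ that leave $\delta_I$ invariant. These also leave $\delta$ invariant. Under any ordering of $I$, the class of the first $i$ letters is determined by the class of the first $i-1$ letters and the $i$-th letter. So the resulting function on $[q]^n$ is given by $n$ tables $[q]^2\to[q]$. The $n!$ orderings thus yield at most $q^{q^2n}$ functions, and $G$ has index less than $\lceil n/2\rceil!$ in the symmetric group on $I$.

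Let $B\subseteq I$ be a smallest set that is fixed pointwise only by the identity of $G$. Then $|G|\le n!/(n-|B|)!$, so $|B|>n/2$. As $I\setminus B$ is smaller than $B$, some $\sigma\in G\setminus\{1\}$ has its support in $B$. Let $\sigma$ move $u$. Some $\sigma'\in G\setminus\{1\}$ fixes $B\setminus\{u\}$ pointwise, and it must move $u$. The supports of $\sigma$ and $\sigma'$ meet exactly in $u$, so their commutator is a $3$-cycle.

Consider the hypergraph on $C$ formed by the supports of all $3$-cycles that leave $\delta$ invariant. By the above it has fewer than $n$ components. On each component these $3$-cycles generate the alternating group. If a component has more than $q$ elements, then every assignment is fixed by some transposition in it, so $\delta$ is invariant under all its permutations. We split the remaining components into singletons and obtain at most $b=nq$ groups.

(ii) The value of $\delta$ depends only on the numbers of occurrences of the letters in each group. Fix distinct letters $a,a'$ and a set $I$ of $q$ elements in one group. Consider $q+1$ assignments $I\to\{a,a'\}$ with $0,\dots,q$ occurrences of $a$. Two of them are equivalent, and their numbers of occurrences of $a$ differ by some $e\in[q]$. So whenever both letters occur at least $q$ times in the group, we can turn $e$ occurrences of $a$ into $a'$ without changing $\delta$. By repetition, we can turn $q!$ occurrences of $a$ into $a'$, provided that both numbers are at least $q$ before and after. Similar assignments are connected by such moves and by permutations within groups.
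\end{proof}

\begin{lemma}\label{lem:labels}
For all $m$ and $q$ there are a finite alphabet $\Gamma$, an \MSO-sentence $\chi$ and a \CMSO-formula $\Phi$ with the following property. Let $\cF$ be an $m$-ary set predicate on $U$. Let $T$ be the tree of a decomposition of $U$ in which $\sim_X$ has at most $q$ classes for every node or bundle $X$. Then:
\begin{enumerate}
\item some $\Gamma$-labelling of $T$, taken together with $\cF$ on the leaves, satisfies $\chi$;
\item for every such labelling, $\Phi$ defines $\cF$ in the labelled tree alone, without parameters.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b$ be given by Lemma~\ref{lem:symmetric}, and put $\ell=q(q+q!)$. The labels partition the children of each inner node into at most $b$ numbered groups, and each group into numbered \emph{slots}. A group with at most $\ell$ elements is split into singleton slots. A larger group is split into $\ell$ singleton slots and one further slot. An assignment of letters from $[q]$ to the children is \emph{basic} if it is constant on every slot.

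Every assignment is similar to a basic one. Indeed, in a group with more than $\ell$ elements, a most frequent letter $a$ occurs at least $q$ times. As long as another letter occurs at least $q+q!$ times, turn $q!$ of its occurrences into $a$. Then move all letters other than $a$ into singleton slots.

The label of an inner node $N$ also contains a relation $R_N$ between basic assignments and letters. The label of a leaf $N$ contains a relation $R_N$ between subsets of $\widehat N$ and letters. The root carries a set of \emph{accepting} letters. As the number of slots at a node is bounded, a finite alphabet suffices.

Let $N$ be a node and $A\subseteq\widehat N$. A \emph{run} on $A$ maps every node $N'\subseteq N$ to a letter $\rho(N')$, subject to two conditions. If $N'$ is a leaf, then $(A\cap\widehat{N'},\rho(N'))\in R_{N'}$. If $N'$ is an inner node, then the restriction of $\rho$ to its children is similar to a basic assignment $z$ with $(z,\rho(N'))\in R_{N'}$. The run is \emph{basic} if $z$ can always be taken to be this restriction itself. The \emph{value} of the run is $\rho(N)$. Runs are expressible in \CMSO, and basic runs in \MSO. The formula $\Phi(A)$ says that $A\subseteq\widehat U$ has a run with an accepting value at the root.

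The sentence $\chi$ states the following conditions.
\begin{description}
\item[(L1)] The groups and slots have the shape described above, and each $R_N$ relates every possible first argument to at least one letter.
\item[(L2)] For every node $N$ and letter $a$, the subsets of $\widehat N$ that have a basic run of value $a$ form a non-empty subfamily of a single class of $\sim_N$. We denote this class by $\kappa_N(a)$.
\item[(L3)] For every inner node $N$, the following function $\delta_N$ is invariant under transpositions within a group. For an assignment $z$ to the children $D$ of $N$, choose $A_D\in\kappa_D(z(D))$, and let $\delta_N(z)$ be the $\sim_N$-class of $\bigcup_DA_D$.
\item[(L4)] A letter $a$ is accepting if and only if $\kappa_U(a)\subseteq\cF$.
\end{description}
The class $\delta_N(z)$ does not depend on the choice of the sets $A_D$, since they can be exchanged one at a time. All four conditions are expressible in \MSO: they refer only to basic runs and to the relations $\sim_X$, an assignment is a $q$-tuple of sets of nodes, and the sets $A_D$ are given by their union. Since $\sim_X$ has at most $q$ classes for every bundle $X$, each $\delta_N$ satisfies the hypothesis of Lemma~\ref{lem:symmetric}.

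To prove (i), choose for every node $N$ a surjection $\kappa_N$ from $[q]$ to the classes of $\sim_N$. These maps determine the functions $\delta_N$, which are surjective as well. Choose the groups by Lemma~\ref{lem:symmetric}(i), and the accepting letters by (L4). For an inner node, let $R_N$ consist of the pairs $(z,a)$ with $z$ basic and $\delta_N(z)=\kappa_N(a)$. For a leaf, let it consist of the pairs $(A,a)$ with $A\in\kappa_N(a)$. By Lemma~\ref{lem:symmetric}(ii), $\delta_N$ takes all its values on basic assignments. Induction from the leaves now shows that (L2) holds with the chosen maps $\kappa_N$. The other conditions hold by construction.

To prove (ii), consider a labelling that satisfies $\chi$. By (L1), every $A\subseteq\widehat U$ has a run. By (L4), it suffices to show that if $A\subseteq\widehat N$ has a run of value $a$, then $A\in\kappa_N(a)$. For a leaf this is (L2). Let $N$ be an inner node, and let $z'$ be the restriction of the run to its children. By induction, $A\in\delta_N(z')$. Let $z$ be basic and similar to $z'$, with $(z,a)\in R_N$. By (L2), for each child $D$ some $A_D\subseteq\widehat D$ has a basic run of value $z(D)$. The union of these sets lies in $\delta_N(z)$ and has a basic run of value $a$. Hence $\kappa_N(a)=\delta_N(z)$, and this equals $\delta_N(z')$ by (L3) and Lemma~\ref{lem:symmetric}(ii).
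\end{proof}

\subsection{The transduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove (i) and (ii) for a set predicate of any arity $m$. Take $q\ge4$ as in Lemma~\ref{lem:decomposition}, and $\Gamma$, $\chi$, $\Phi$ as in Lemma~\ref{lem:labels}. The transduction $\tau$ performs the following steps.
\begin{enumerate}[label=\arabic*.]
\item Guess the parameters for the formula of Lemma~\ref{lem:decomposition}.
\item Check that they define a decomposition in which $\sim_X$ has at most $q$ classes for every node or bundle $X$. The latter says that among any $q+1$ subsets of $\widehat X$ two are equivalent.
\item Construct the tree of the decomposition by Lemma~\ref{lem:rep}, keeping $\cF$ on its leaves.
\item Guess a $\Gamma$-labelling, check $\chi$, and forget everything but the labelled tree.
\end{enumerate}
Item (i) follows from Lemmas~\ref{lem:decomposition} and~\ref{lem:labels}(i). Item (ii) follows from Lemma~\ref{lem:labels}(ii).

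For (iii), note that being laminar is \MSO-definable. On a laminar input we let $\tau$ use $\cF$ itself as the decomposition. No member of $\cF$ crosses a node or bundle $X$. So the class of $A\subseteq X$ depends only on whether $A$ is empty, equal to $X$, another member of $\cF$, or none of these. There are at most four classes, and the check in step~2 succeeds.
\end{proof}

\subsection{Beyond set systems}

\begin{proof}[Proof of Corollary~\ref{cor:optimal}]
By Theorem~\ref{thm:optimal}, it suffices to define the predicates $\lambda(X)\le j$. For the cut-rank function of a graph, we state that all minors with $j+1$ rows of the adjacency matrix between $X$ and its complement vanish. For a matroid on $E$ with rank function $r$, we have $\lambda(X)=r(X)+r(E\setminus X)-r(E)$. This is at most $j$ if and only if the union of a basis of $X$ and a basis of $E\setminus X$ can be made independent by deleting at most $j$ elements.
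\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:structures}]
Let the symbols be $Q_1,\dots,Q_r$, of arity at most $a$. Let $\cF$ consist of the tuples $(Y_1,\dots,Y_r,Z_1,\dots,Z_a)$ such that, for some $i$, we have $Y_i=U$, all other $Y_j$ are empty, and $Q_i$ holds for the initial segment of $Z_1,\dots,Z_a$ of the appropriate length. The structure and $\cF$ are \MSO-definable from each other without parameters. By Lemma~\ref{lem:comp}, the rank of a set in either of them is bounded in terms of its rank in the other. The first statement therefore follows from the proof of Theorem~\ref{thm:main} with $m=r+a$.

Labelled trees have bounded hyper-rankwidth, as witnessed by the singletons and the node sets of the rooted subtrees. Every step of a \CMSO-transduction preserves bounded hyper-rankwidth. For colouring and filtering this is clear. For copying, we keep the copies of an element together. For interpretations, we use Lemma~\ref{lem:comp} and restrict the decomposition to the new universe. This proves the second statement.
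\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
Definable classes are recognizable by Theorem~\ref{thm:back}. Conversely, let $\mathcal K$ be recognizable and of hyper-rankwidth at most $k$. Take $\tau$ from Corollary~\ref{cor:structures}, and let $\sigma$ be the \CMSO-interpretation that recovers the input from the tree. Some \CMSO-sentence $\psi$ defines the trees $T$ with $\sigma(T)\in\mathcal K$. A structure lies in $\mathcal K$ if and only if it has a $\tau$-image satisfying $\psi$, and Theorem~\ref{thm:back} applies.

Now consider a matroid on $E$, represented over a finite field, and let $X\subseteq E$. All dependent subsets of $X$ are $\sim_X$-equivalent. The class of an independent set is determined by the intersection of its span with the space $\langle X\rangle\cap\langle E\setminus X\rangle$, which has dimension $\lambda(X)$. So over a fixed finite field, bounded branch-width implies bounded hyper-rankwidth.
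\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decreasing}]
As in the proof of Corollary~\ref{cor:structures}, we may assume that each structure consists of one set predicate. By Lemma~\ref{lem:decomposition}, a decomposition of bounded width is definable in $\mathbb A$. By assumption, it also has bounded width with respect to $\rk_{\mathbb B}$. By Lemma~\ref{lem:labels}, a fixed \CMSO-formula defines $\mathbb B$ in some labelling of its tree. The transduction constructs the tree from $\mathbb A$, guesses the labelling and applies this formula. Coding each set of nodes by two sets of elements, as in Lemma~\ref{lem:torsos}, even removes the need for copying.
\end{proof}

\section{The need for counting quantifiers}\label{sec:counting}

Counting occurs in Theorem~\ref{thm:main} only in the formula $\Phi$ that reads the set system off the tree. It cannot be removed there.

\begin{theorem}
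For $k\ge2$, items (i) and (ii) of Theorem~\ref{thm:main} cannot both hold with an \MSO-formula $\Phi$, even if $\tau$ is allowed to be a \CMSO-transduction.
\end{theorem}
\begin{proof}
Suppose that they do. By the standard composition argument for \MSO (see~\cite{CE}), there is $n$ with the following property: if a node of a labelled tree has at least $n$ isomorphic subtrees rooted at its children, then adding one more does not change the truth of $\Phi(X)$. Here membership in $X$ is regarded as part of the labels. We may assume that $n\ge1$.

Let $\cF$ consist of the subsets of even size of a large set $U$. Every set has rank at most $2$, so there is a $\tau$-image $T$. All colouring steps of a transduction can be moved to its beginning~\cite{CE}. Thus $T$ is determined by a colouring of $U$ with a bounded number of colours. Choose a set $C$ of $2n+1$ elements with identical colours. Every permutation of $C$ is an automorphism of the coloured input, and so extends to an automorphism of $T$.

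It follows that the least common ancestors of the pairs in $C$ all have the same depth, and hence coincide. The elements of $C$ therefore lie in distinct subtrees rooted at children of one node. These subtrees are isomorphic, by isomorphisms that match the elements of $C$. By the choice of $n$, the formula $\Phi$ does not distinguish a subset of $C$ of size $n$ from one of size $n+1$. Exactly one of the two belongs to $\cF$, a contradiction.
\end{proof}

\end{document}
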